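\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hA}{\widehat A}
\newcommand{\tv}{\tilde v}
\newcommand{\db}{\bar\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{lemA}{Lemma A}
\newtheorem*{thmB}{Theorem B}

\begin{document}

\title{\bf On random surfaces of hyperbolic type\\ and the Zamolodchikov formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Liouville field in the unit disc, with positive cosmological constant and any $\gamma\in(0,2)$, converges as its boundary values tend to $+\infty$. The limit is M\"obius invariant, and its one-point function is the one predicted by A.~and Al.~Zamolodchikov for Liouville theory on the pseudosphere. We obtain two corollaries. A simply connected Riemann surface carries a Liouville field if and only if it is hyperbolic. The Liouville measure of typical closed surfaces of large genus, such as those glued at random from equilateral triangles, converges locally to that of the pseudosphere.
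\end{abstract}

\tableofcontents

\section{Introduction and results}

An infinite triangulation of the plane, built from equilateral triangles, is a Riemann surface conformally equivalent either to the plane (the parabolic case) or to the disc (the hyperbolic case). Gill and Rohde \cite{GR}, following Benjamini and Schramm \cite{BS}, proved parabolicity for a large class of random triangulations, including the UIPT of \cite{AS}. Behind the type problem lies the question of what the surface looks like once it is uniformized. Duplantier and Sheffield \cite{DS} conjectured that its area measure approximates Liouville quantum gravity. For planar models this has been proved in several forms; see \cite{GMS}, \cite{HS} and the recent preprints \cite{HY}, \cite{O}.

There are equally natural random maps on the hyperbolic side. The triangulations of Curien \cite{C} are the local limits of uniform triangulations of high genus \cite{BuL}, and their near-critical scaling limit is the hyperbolic Brownian plane \cite{Bu}. (See \cite{AHNR} for the type problem in this setting.) Compared with the UIPT, these models penalize area exponentially. One therefore expects their uniformization to be described by a M\"obius invariant random field in the disc, whose law is locally that of a free field weighted by $\exp(-\mu\cdot\text{area})$.

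Physicists call this object Liouville theory on the {\it pseudosphere}. It goes back to D'Hoker and Jackiw \cite{DJ}, and A.~and Al.~Zamolodchikov \cite{ZZ} predicted an exact formula for its one-point function. The probabilistic constructions of Liouville theory \cite{DKRV}, \cite{HRV}, \cite{GRV}, and the proofs of the DOZZ and FZZ formulas \cite{KRV2}, \cite{ARS}, concern compact surfaces of finite total area. To our knowledge, the pseudosphere has not been constructed and the formula has not been proved. We do both.

Fix $\gamma\in(0,2)$ and $\mu>0$, and set
$$b=\frac\gamma2,\qquad Q=b+\frac1b,\qquad \Delta_\alpha=\frac\alpha2\Bigl(Q-\frac\alpha2\Bigr).$$
For a field $\phi$ with circle averages $\phi_\eps$, let $A=A_\phi=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma\phi_\eps(z)}d^2z$ be its area measure. A conformal map $\psi$ acts on fields by
\begin{equation}\label{change}
\phi\mapsto\phi\circ\psi+Q\log|\psi'|.
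\end{equation}
Let $\P_M$ be the law of the Gaussian free field in the unit disc $\D$ with constant boundary values $M$, weighted by $e^{-\mu A(\D)}$ and normalized. A {\it Liouville field} is a random field that has this form in every disc, given its values outside that disc (Definition \ref{def}).

\begin{thm}\label{main}
There is a Liouville field $\P^+$ on $\D$ such that $\P_M(E)\to\P^+(E)$ as $M\to\infty$, for every event $E$ determined by the field in a compact set. It is invariant under the M\"obius group of $\D$, and it stochastically dominates every Liouville field on $\D$. For all $\alpha<Q$ and $z\in\D$,
$$\lim_{\eps\to0}\eps^{\alpha^2/2}\,\E^+\bigl[e^{\alpha\phi_\eps(z)}\bigr]=\frac{U(\alpha)}{(1-|z|^2)^{2\Delta_\alpha}},$$
where
\begin{equation}\label{ZZ}
U(\alpha)=\left(\pi\mu\,\frac{\Gamma(b^2)}{\Gamma(1-b^2)}\right)^{-\alpha/\gamma}
\frac{Q\;\Gamma(bQ)\,\Gamma(Q/b)}{(Q-\alpha)\,\Gamma\bigl(b(Q-\alpha)\bigr)\,\Gamma\bigl((Q-\alpha)/b\bigr)}.
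\end{equation}
\end{thm}

This is the basic solution of \cite{ZZ}, known as the $(1,1)$ ZZ brane; our $\alpha$ is twice theirs. The first consequence settles the type problem for Liouville fields.

\begin{cor}\label{cortype}
A simply connected Riemann surface carries a Liouville field if and only if it is hyperbolic. On $\D$, the only M\"obius invariant Liouville field whose mean exists (as a distribution) is $\P^+$.
\end{cor}

The second is a hyperbolic counterpart of the theorems of \cite{BS} and \cite{GR} on distributional limits. Every closed hyperbolic surface carries the Liouville field of \cite{GRV}, recalled in Section \ref{S:limits}. We call a random rooted surface $(X,o)$ {\it unbiased} if, given $X$, the root is uniform with respect to hyperbolic area.

\begin{cor}\label{corlimit}
Let $(X_n,o_n)$ be random unbiased closed hyperbolic surfaces. Suppose that the injectivity radius at $o_n$ tends to $\infty$ in law, and that the reciprocals of the systoles are tight. Lift the area measure of the Liouville field of $X_n$ to $\D$ by a covering map sending $0$ to $o_n$. Then the lifts converge in law, in the vague topology, to the area measure of $\P^+$.
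\end{cor}

The hypotheses hold for the surface obtained by pairing the sides of $2n$ equilateral triangles uniformly at random \cite{BM}, \cite{Ra}, and for Weil--Petersson random surfaces of large genus \cite{Mi}, \cite{Mo}.

We expect that for $\gamma=\sqrt{8/3}$ the field $\P^+$, rooted at a point typical for its area, is the uniformized hyperbolic Brownian plane. We do not prove this, nor the convergence of any discrete map to $\P^+$.

\medskip
Here is the plan of the proof. Classically, the solutions of $\nabla^2u=e^{2u}$ with boundary values $M$ increase to the largest solution, which gives the hyperbolic metric \cite{Ah}, \cite{Os}. Monotonicity in $M$ carries over to $\P_M$ by the lattice correlation inequalities of constructive field theory \cite{GRS}, \cite{AH}. The classical barrier argument does not carry over, because renormalization destroys the Jensen bound $\E e^{\gamma\phi}\geq e^{\gamma\E\phi}$. We use instead that a M\"obius map changes the boundary values by a bounded amount. This bounds the expected area of compact sets, and log-concavity then bounds the field.

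\begin{prop}\label{compact}
For every $r<1$, the restrictions of the measures $\P_M$, $M\geq0$, to $\{|z|<r\}$ have uniformly integrable densities with respect to a fixed Gaussian free field.
\end{prop}

To find $U$ we follow the route of \cite{ZZ}. Write $V_\alpha=\lim\eps^{\alpha^2/2}e^{\alpha\phi_\eps}$, and $\la\cdot\ra_M$ for expectation under $\P_M$. Correlations containing $V_{-b}$ should satisfy a second order (BPZ) differential equation. For $\P_M$ they do not, since constant boundary values are not conformally invariant. We compute the defect by Gaussian integration by parts, in the manner of \cite{KRV1}. It is a derivative with respect to the boundary values, and monotonicity forces it to vanish in the limit. The decay of correlations, a postulate in \cite{ZZ}, comes from two correlation inequalities. We obtain the following formula, also predicted in \cite{ZZ}.

\begin{prop}\label{twopoint}
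Let $\alpha<Q$, let $z\neq x$ be points of $\D$, and set $\eta=\bigl|\frac{z-x}{1-\bar xz}\bigr|^2$. Then
$$\lim_{M\to\infty}\frac{\la V_{-b}(z)V_\alpha(x)\ra_M}{\la V_{-b}(z)\ra_M\,\la V_\alpha(x)\ra_M}
=\eta^{b\alpha/2}\;{}_2F_1\bigl(b\alpha,\,1+b^2;\,2+2b^2;\,1-\eta\bigr).$$
\end{prop}

Letting $z\to x$ gives a difference equation for $U$. Since $U$ is log-concave, this equation determines it up to two constants, as in the Bohr--Mollerup theorem. The dual equation and the analytic continuation in $\alpha$ used in \cite{KRV2} are not needed.

\section{Fields, boundary values, and correlations}

In this section we collect the inequalities we need, construct $\P^+$, and compute its correlations.

\subsection{Liouville fields}

Write $B_r=\{|z|<r\}$ and $\nu(w)=\int w\,d\nu$. For a disc $B$, let $G_B(x,y)=-\log|x-y|+O(1)$ be the Green function, $R_B$ the conformal radius, and $h_B$ the free field with covariance $G_B$. We omit the subscript when $B=\D$, so that
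$$G(x,y)=\log\frac{|1-x\bar y|}{|x-y|},\qquad R(x)=1-|x|^2.$$
If $H$ is harmonic in $B$ and $\phi=H+h_B$, then $A_\phi=e^{\gamma H}R_B^{\gamma^2/2}\hA$. Here $\hA$ is the multiplicative chaos of $h_B$, normalized so that its mean is Lebesgue measure. The following facts are standard.

\begin{lemA}[\cite{DS}, \cite{RV}, \cite{DKRV}]
Under \eqref{change}, the area measure is pulled back by $\psi$. The measure $\hA$ has no atoms, and the mass of a nonempty open set has finite moments of all negative orders. For $\alpha<Q$ there is $p\in(0,1)$ such that, locally uniformly in $x$,
$$\E\Bigl[\Bigl(\int_{|y-x|<\delta}|y-x|^{-\gamma\alpha}\hA(dy)\Bigr)^p\Bigr]\to0\quad\text{as }\delta\to0.$$
\end{lemA}

For a weight $w\geq0$ with $A(w)<\infty$ almost surely, let $\P_{B,H,w}$ be the law of $H+h_B$ weighted by $e^{-A(w)}/Z$, where $Z=Z(H,w)=\E[e^{-A(w)}]$. We omit $B$ if $B=\D$, and $w$ if $w\equiv\mu$.

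\begin{defn}\label{def}
A {\bf Liouville field} on a Riemann surface is a random distribution in each chart, transforming by \eqref{change}, with the following two properties for every closed disc $\overline B$ contained in a chart. Near $\overline B$, its law is absolutely continuous with respect to a free field. Given the field outside $B$, its law in $B$ is $\P_{B,H}$, where $H$ is the harmonic extension of its values on $\partial B$.
\end{defn}

By the Markov property of the free field, $\P_M$ is a Liouville field. In the definition, $H$ is unbounded near $\partial B$. However,
\begin{equation}\label{finite}
\int_Be^{\gamma H}R_B^{\gamma^2/2}<\infty\quad\text{almost surely},
\end{equation}
because for a free field this integral is the conditional expectation of $A(B)$.

Now let $B=\D$ and let $H$ be continuous up to the boundary. For distinct points $x_j$ and $\alpha_j<Q$, the Cameron--Martin formula gives
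\begin{equation}\label{CM}
\Bigl\la\prod_jV_{\alpha_j}(x_j)\Bigr\ra_{H,w}=\prod_je^{\alpha_jH(x_j)}R(x_j)^{\alpha_j^2/2}\prod_{j<k}e^{\alpha_j\alpha_kG(x_j,x_k)}\;
\frac{Z\bigl(H,we^{\gamma\sum\alpha_jG(x_j,\cdot)}\bigr)}{Z(H,w)}.
\end{equation}
For bounded $w$, Gaussian integration by parts shows that the mean $u=u_{H,w}$ of $\phi$ is a continuous function satisfying
\begin{equation}\label{motion}
\nabla^2u=2\pi\gamma\,w\,\la V_\gamma\ra_{H,w},
\end{equation}
and $w\la V_\gamma\ra_{H,w}$ is the density of the mean of $wA$.

We write $\P\preceq\P'$ if the two fields can be coupled so that $\phi'-\phi$ is a nonnegative distribution. This relation passes to weak limits, and in such a coupling $A_\phi\leq A_{\phi'}$.

\begin{lemma}\label{ineq}
\begin{enumerate}
\item[(a)] If $H\leq H'$ and $w\geq w'$, then $\P_{H,w}\preceq\P_{H',w'}$.
\item[(b)] Under $\P_{H,w}$, increasing functions of averages of $\phi$ against positive measures are positively correlated.
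\item[(c)] $\log Z(H,we^s)$ is a concave functional of the function $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that the weights are bounded and continuous off a null set. Replace $\phi$ by the discrete free field with boundary values $H$ on a fine square lattice, and $A(w)$ by the corresponding sum $\sum_yc_yw(y)e^{\gamma\phi(y)}$, $c_y>0$. The discrete field and measure converge jointly in law to $(\phi,A)$; see \cite[Section 5]{RV} and \cite{Sh}. Since $e^{-A(w)}\leq1$, the weighted laws and the constants $Z$ converge too.

On the lattice, the density is a ferromagnetic Gaussian density times a product of functions of one variable. So the FKG inequality holds, which is (b). The ratio of the densities for $(H',w')$ and $(H,w)$ is increasing in $\phi$, which gives (a). The integrand defining $Z(H,we^s)$ is log-concave jointly in $(\phi,s)$, so (c) is Pr\'ekopa's theorem \cite{BL}. The singular weights of \eqref{CM} are reached by truncation.
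\end{proof}

In particular $\la V_\alpha(x)\ra_{H,w}$ is increasing in $H$ and decreasing in $w$ for $\alpha>0$, and the reverse holds for $\alpha<0$.

For a measure $\rho$ of finite energy, $\log\la e^{t(\phi,\rho)}\ra-t^2(\rho,G\rho)/2$ is concave in $t$, by (c) and the Cameron--Martin formula. Comparing with the tangent at $t=0$ gives the Brascamp--Lieb bounds
\begin{equation}\label{BL}
\la e^{t(\phi,\rho)}\ra\leq e^{t(u,\rho)+t^2(\rho,G\rho)/2},\qquad \la V_\gamma(x)\ra\leq e^{\gamma u(x)}.
\end{equation}

\subsection{Raising the boundary values}

If $\psi$ is a M\"obius map of $\D$, then \eqref{change} carries $\P_M$ to $\P_{M+Q\log|\psi'|}$. The function $\log|\psi'|$ is bounded, and this fact drives the whole construction.

\begin{lemma}\label{area}
For each $r<1$ there is $K$ such that $\mu\,\E_M[A(B_r)]\leq K$ for all $M$.
\end{lemma}

\begin{proof}
Under $\P_M$, the field $\phi-M$ has law $\P_{0,\mu e^{\gamma M}}$. By Lemma \ref{ineq}(a), $u_M(0)-M$ is therefore decreasing in $M$. Let $\psi(y)=(y+z)/(1+\bar zy)$, so that $Q\log|\psi'|\leq c:=Q\log\frac{1+|z|}{1-|z|}$. Then
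$$u_M(z)+Q\log(1-|z|^2)=u_{M+Q\log|\psi'|}(0)\leq u_{M+c}(0)\leq u_M(0)+c.$$
Hence $u_M(z)-u_M(0)\leq-2Q\log(1-|z|)$. Since $u_M$ is radial, \eqref{motion} gives for $r<s<1$
$$u_M(s)-u_M(0)=\gamma\mu\int_{B_s}\log\frac s{|y|}\,\la V_\gamma(y)\ra_M\,d^2y\geq\gamma\mu\log\frac sr\;\E_M[A(B_r)].\qedhere$$
\end{proof}

Fix $B=B_r$, and let $\P^B_M=\P_{M,\mu1_{\D\setminus B}}$ be the field with the interaction removed from $B$. Under $\P^B_M$ we have $\phi=H+h_B$ in $B$, where $H$ is a random harmonic function and $h_B$ is independent of the field outside $B$.

\begin{lemma}\label{compare}
For every compact $B'\subset B$ and every $p>0$ there is $C$ such that, for all $M\geq0$,
$$\P_M\leq C\,\P_M^B,\qquad \E^B_M[A(B)]\leq C,\qquad \E^B_M\bigl[e^{p\sup_{B'}|H|}\bigr]\leq C.$$
\end{lemma}

\begin{proof}
Under $\P^B_M$, the mean of $\phi$ is radial and harmonic in $B$, so it equals a constant $m$ there. By Lemma \ref{ineq}(a), $m\geq u_0(0)$. We will bound $m$ from above.

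By \eqref{BL}, $\E^B_M[A(B)]\leq\pi e^{\gamma m}$. The supremum of $|H-m|$ on $B'$ is at most a constant times its average over a circle in $B$ surrounding $B'$. Each value of $H$ is a linear functional of $\phi$, so \eqref{BL} and Jensen's inequality give
\begin{equation}\label{osc}
\E^B_M\bigl[e^{p\sup_{B'}|H-m|}\bigr]\leq C_p.
\end{equation}
Take a closed disc for $B'$. Since $A(B)\geq e^{\gamma\inf_{B'}H}A_{h_B}(B')$, Lemma A and \eqref{osc} yield
\begin{equation}\label{negative}
\E^B_M[A(B)^{-p}]\leq C_p\,e^{-p\gamma m}\quad\text{for all }p>0.
\end{equation}

Now consider $\zeta(s)=\E^B_M[\exp(-\mu e^sA(B))]$. By Lemma \ref{ineq}(c), $\log\zeta$ is concave. Its derivative at $0$ is $-\mu\E_M[A(B)]\geq-K$, so its derivative is at least $-K$ on $(-\infty,0]$. If $m>0$, it follows from this and Jensen's inequality that
$$\zeta(0)\geq e^{-K\gamma m}\,\zeta(-\gamma m)\geq e^{-K\gamma m-\pi\mu}.$$
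On the other hand, \eqref{negative} gives $\zeta(0)\leq C_p'e^{-p\gamma m}$. Choosing $p>K$, we see that $m$ is bounded independently of $M$.

This proves the last two claims. The first follows because $d\P_M/d\P^B_M\leq1/\zeta(0)$ and $\zeta(0)\geq\exp(-\pi\mu e^{\gamma m})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
Take concentric discs $B_r\Subset B'\Subset B$. If $\sup_{B'}|H|\leq L$, then $H$ agrees on $B_r$ with a function of Cameron--Martin norm $O(L)$. So for an event $E$ determined in $B_r$,
$$\P_M(E)\leq C\,\P^B_M\bigl(\sup\nolimits_{B'}|H|>L\bigr)+Ce^{CL^2}\,\P(h_B\in E)^{1/2}.$$
By Lemma \ref{compare}, the first term tends to $0$ as $L\to\infty$, uniformly in $M$.
\end{proof}

For test functions $\rho\geq0$, the quantities $\la e^{(\phi,\rho)}\ra_M$ increase with $M$, and they are bounded by Lemma \ref{compare}. They determine the law of $\phi$, and the laws are tight by Proposition \ref{compact}. So $\P_M$ converges weakly to a limit $\P^+$, and $\P_M\preceq\P^+$.

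By uniform integrability, $\P^+$ is locally absolutely continuous with respect to a free field, and $\E_M[F]\to\E^+[F]$ for every bounded measurable function $F$ of the field in a compact set. The conditional law in Definition \ref{def} is expressed by identities between such expectations. Hence $\P^+$ is a Liouville field. Since $\P_{M+Q\log|\psi'|}$ lies between $\P_{M-c}$ and $\P_{M+c}$ for some $c=c(\psi)$, the limit is M\"obius invariant.

Let $\P^+_r$ be the field on $B_r$ obtained from $\P^+$ by dilation, using \eqref{change}.

\begin{lemma}\label{max}
The restriction to $B_r$ of a Liouville field on a domain containing $B_r$ is dominated by $\P_r^+$.
\end{lemma}

\begin{proof}
Let $s<t<r$, and let $H$ be the harmonic extension of the field from $\partial B_t$. It is bounded on $\overline{B_s}$, so $\P_{B_s,H}\preceq\P_s^+$.

Realize $h_{B_s}$ as the orthogonal projection of $h_{B_t}$ given by the Markov property. Then on $B_s$ the normalized chaos of $h_{B_s}$ is the conditional expectation of that of $h_{B_t}$. By \eqref{finite} and martingale convergence, the total area of $H+h_{B_s}$ converges in $L^1$ to that of $H+h_{B_t}$ as $s\uparrow t$. Hence $\P_{B_s,H}\to\P_{B_t,H}$, and $\P_{B_t,H}\preceq\P^+_t$. Average over $H$ and let $t\uparrow r$.
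\end{proof}

\begin{lemma}\label{meanarea}
Let $\phi$ be a M\"obius invariant Liouville field on $\D$ whose mean exists. Then
\begin{equation}\label{GB}
\E[A(d^2z)]=\frac{2Q}{\pi\gamma\mu}\,\frac{d^2z}{(1-|z|^2)^2}.
\end{equation}
\end{lemma}

\begin{proof}
If $u$ is the mean, then $u+Q\log(1-|z|^2)$ is an invariant distribution, hence a constant. So $\nabla^2u=4Q/(1-|z|^2)^2$. Gaussian integration by parts under the conditional laws $\P_{B,H}$ gives $\nabla^2u=2\pi\gamma\mu\,\E[A]$, as in \eqref{motion}.
\end{proof}

By Lemma \ref{compare}, averages of $\phi$ have exponential moments bounded uniformly in $M\geq0$. So the mean of $\P^+$ exists and is the limit of $u_M$, and \eqref{GB} holds for $\P^+$.

\subsection{The two-point function}

Fix $\alpha<Q$, write $F_H(z,x)=\la V_{-b}(z)V_\alpha(x)\ra_H$, and let $\eta=e^{-2G(z,x)}$ be as in Proposition \ref{twopoint}. From now on, and until \eqref{ZZ} is proved, $U$ denotes the function defined by the next lemma.

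\begin{lemma}\label{limits}
\begin{enumerate}
\item[(a)] As $M\to\infty$, $\la V_\alpha(x)\ra_M$ converges to $U(\alpha)(1-|x|^2)^{-2\Delta_\alpha}$, where $U$ is a positive, finite, log-concave function on $(-\infty,Q)$. This limit equals $\lim_{\eps\to0}\eps^{\alpha^2/2}\E^+[e^{\alpha\phi_\eps(x)}]$.
\item[(b)] The ratio $F_M(z,x)/(\la V_{-b}(z)\ra_M\la V_\alpha(x)\ra_M)$ lies between $1$ and $\eta^{b\alpha/2}$. It converges to a function $\Phi(\eta)$ of $\eta$ alone.
\item[(c)] $\eta^{-b\alpha/2}\,\Phi(\eta)\to U(\alpha-b)/(U(\alpha)U(-b))$ as $\eta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=B_r$ contain the points $x_j$. Apply the Cameron--Martin formula to $h_B$ under $\P^B_M$. With $\zeta(0)\in[1/C,1]$ as in Lemma \ref{compare}, we get
\begin{multline}\label{local}
\Bigl\la\prod_jV_{\alpha_j}(x_j)\Bigr\ra_M=\frac1{\zeta(0)}\prod_jR_B(x_j)^{\alpha_j^2/2}\prod_{j<k}e^{\alpha_j\alpha_kG_B(x_j,x_k)}\\
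\times\E^B_M\Bigl[e^{\sum\alpha_jH(x_j)}\exp\Bigl(-\mu\int_Be^{\gamma\sum\alpha_jG_B(x_j,\cdot)}dA\Bigr)\Bigr].
\end{multline}
Let $\alpha_+=\max(\alpha,0)$. By Lemma \ref{compare} and Lemma A, the following hold under $\P^B_M$, uniformly in $M\geq0$. The supremum of $|H|$ on a compact set has bounded exponential moments, the mass $A(B)$ is tight, and
\begin{equation}\label{small}
\int_{|y-x|<\delta}|y-x|^{-\gamma\alpha_+}A(dy)\to0\quad\text{in probability as }\delta\to0.
\end{equation}

(a) It follows that $\la V_\alpha(x)\ra_M$ is bounded above and away from $0$. It is monotone in $M$, so it converges. For a M\"obius map $\psi$, formula \eqref{CM} gives
$$|\psi'(x)|^{2\Delta_\alpha}\la V_\alpha(\psi(x))\ra_M=\la V_\alpha(x)\ra_{M+Q\log|\psi'|}.$$
The right side lies between its values for $M-c$ and $M+c$, which gives the dependence on $x$. Log-concavity follows from \eqref{CM} at $x=0$ and Lemma \ref{ineq}(c).

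If $V_\alpha(x)$ is replaced by $\eps^{\alpha^2/2}e^{\alpha\phi_\eps(x)}$, then \eqref{local} holds with $G_B(x,\cdot)$ truncated on $\{|y-x|<\eps\}$. By \eqref{small}, the resulting error tends to $0$ uniformly in $M$. So the limits in $\eps$ and $M$ can be exchanged.

(b) By \eqref{CM},
\begin{equation}\label{factor}
F_H(z,x)=\eta^{b\alpha/2}\;\la V_\alpha(x)\ra_H\;\la V_{-b}(z)\ra_{H,\,\mu e^{\gamma\alpha G(x,\cdot)}}.
\end{equation}
If $\alpha>0$, the weight in the last factor is at least $\mu$, so the ratio is at least $\eta^{b\alpha/2}$ by Lemma \ref{ineq}(a). It is at most $1$ by Lemma \ref{ineq}(b). If $\alpha<0$, both inequalities are reversed.

Both expectations on the right of \eqref{factor} are monotone in $H$, and by what we have shown they are bounded above and below for $H=M\geq0$. So they converge. The limit of the ratio is M\"obius invariant by the argument in (a).

(c) In \eqref{local}, put the charge $\alpha$ at $0$ and $-b$ at $z$, and let $z\to0$. The weight converges to $e^{\gamma(\alpha-b)G_B(0,\cdot)}$ uniformly away from $0$, and near $0$ it is at most $C|y|^{-\gamma\alpha_+}$. Hence $|z|^{-b\alpha}F_M(z,0)\to\la V_{\alpha-b}(0)\ra_M$, uniformly in $M$.
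\end{proof}

The differential equation rests on an algebraic identity. Consider the points $y_0=z$, $y_1=x$, $y_2,\dots,y_{n+1}$, with charges $a_0=-b$, $a_1=\alpha$, and $a_j=\gamma$ for $j\geq2$. Their free field correlation is
$$I_n=\prod_je^{a_jM}R(y_j)^{a_j^2/2}\prod_{j<k}e^{a_ja_kG(y_j,y_k)}.$$
Define the following functions of $y$, which depend on the parameter $z$:
$$v=\frac1{z-y},\qquad t=\frac{\bar y}{1-z\bar y},\qquad \tv=\bar y^2t,\qquad f_z=Q\,(t^2+\bar yt).$$
Define also the operators
\begin{align*}
L_0&=b^{-2}\partial_z^2+\tv(z)\,\db_z+\Delta_{-b}\,(\db\tv)(z),\\
L_j&=v(y_j)\,\partial_{y_j}+\tv(y_j)\,\db_{y_j}+\Delta_{a_j}\,(\partial v+\db\tv)(y_j)\qquad(j\geq1).
\end{align*}

\begin{lemma}\label{algebra}
$\displaystyle\sum_{j\geq0}L_jI_n=\Bigl(\sum_{j\geq0}a_jf_z(y_j)\Bigr)I_n.$
\end{lemma}

\begin{proof}
Write $s_j=\bar y_j$, and $v_j,t_j,\tv_j$ for the values at $y_j$. Up to a constant,
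\begin{equation}\label{logI}
\log I_n=-\frac12\sum_{j<k}a_ja_k\log(y_j-y_k)+\frac12\sum_{j,k}a_ja_k\log(1-y_js_k)-\frac12\sum_{j<k}a_ja_k\log(s_j-s_k).
\end{equation}
Clearing denominators verifies that $\db\tv=t^2+2\bar yt$ and
\begin{equation}\label{differences}
\begin{aligned}
\frac{v_j-v_k}{y_j-y_k}&=v_jv_k, &\qquad \frac{s_kv_j+y_j\tv_k}{1-y_js_k}&=v_jt_k-s_kt_k,\\
\frac{z\tv_k}{1-zs_k}&=t_k^2-s_kt_k, & \frac{\tv_j-\tv_k}{s_j-s_k}&=t_jt_k+s_jt_j+s_kt_k.
\end{aligned}
\end{equation}
Below, $j$ runs over $j\geq1$ and $k$ over $k\geq0$. Set $S=\sum a_jv_j$, $T=\sum a_kt_k$ and $a=\sum a_k$. Then $\partial_z\log I_n=\frac b2(S+T)$. After division by $I_n$, the left side of the lemma is the sum of the following five lines. The first comes from $\partial_z^2$, the next three from the first order terms applied to the three sums in \eqref{logI}, and the last from the terms of order zero.
\begin{align*}
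&\tfrac14(S+T)^2-\tfrac1{2b}\textstyle\sum a_jv_j^2+\tfrac1{2b}\sum a_kt_k^2,\\
&-\tfrac14S^2+\textstyle\sum\bigl(\tfrac14a_j^2-\tfrac b2a_j\bigr)v_j^2,\\
&-\tfrac12ST+\tfrac a2\textstyle\sum a_ks_kt_k+\tfrac b2\sum a_kt_k^2,\\
&-\tfrac14T^2+\tfrac14\textstyle\sum a_k^2t_k^2-\tfrac12\sum a_k(a-a_k)s_kt_k,\\
&\textstyle\sum\Delta_{a_j}v_j^2+\sum\Delta_{a_k}(t_k^2+2s_kt_k).
\end{align*}
The terms in $S$ and $T$ cancel. Since $\Delta_{a_k}=\frac Q2a_k-\frac14a_k^2$, the coefficient of $v_j^2$ is $0$, and the coefficients of $t_k^2$ and $s_kt_k$ both equal $Qa_k$.
\end{proof}

For a harmonic function $f$, continuous up to the boundary, let $D_f$ denote the derivative with respect to $H$ at $H=M$ in the direction $f$. We extend it complex linearly in $f$. The function $f_z$ is antiholomorphic, hence harmonic, and the right side of Lemma \ref{algebra} is $D_{f_z}I_n$.

\begin{lemma}\label{defect}
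As distributions on $\{z\neq x\}$, we have $(L_0+L_1)F_M=D_{f_z}F_M$.
\end{lemma}

\begin{proof}
Let $W(y)=\mu I_1/I_0$, regarded as a function of $y=y_2$. By \eqref{CM},
$$Z(M,\mu)\,F_M=I_0\,\E\bigl[e^{-\hA(W)}\bigr].$$
Since $\la V_\gamma\ra_M$ is radial and $f_z(0)=0$, we have $D_{f_z}Z=0$. So it suffices to show that $\mathcal L=L_0+L_1-D_{f_z}$ annihilates the right side. We keep $(z,x)$ in a compact subset of $\{z\neq x\}$.

\smallskip
{\it Integration by parts.} Because $\Delta_\gamma=1$, the operator $L_2$ is the divergence $Lw=\partial(vw)+\db(\tv w)$. Let $K(y,y')$ be obtained by applying $v\partial+\tv\db$ to $G(y,y')$ in each variable and adding. For smooth $w\geq0$ with compact support in $\D\setminus\{z\}$, we claim that
\begin{equation}\label{ibp}
\E\Bigl[e^{-\hA(w)}\Bigl(\hA(Lw)-\frac{\gamma^2}2\iint K(y,y')\,w(y)w(y')\,\hA(dy)\hA(dy')\Bigr)\Bigr]=0.
\end{equation}
Mollify $h$ with a smooth radial kernel, and let $G_\eps$ and $\hA_\eps$ be the resulting covariance and normalized chaos. The mean of the measure $e^{-\hA_\eps(w)}\hA_\eps$ has density
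$$y\mapsto\E\bigl[\exp\bigl(-\hA_\eps(we^{\gamma^2G_\eps(y,\cdot)})\bigr)\bigr].$$
Integrating by parts against $Lw$ and symmetrizing gives \eqref{ibp} with $\hA_\eps$ and the corresponding kernel $K_\eps$. Since $v$ and $\tv$ are Lipschitz on the support of $w$, the kernels $K_\eps$ are uniformly bounded there. They converge to $K$ locally uniformly off the diagonal, and $\hA$ has no atoms. The second term is thus bounded and converges in probability, and the first converges in $L^1$. This proves \eqref{ibp}.

\smallskip
{\it Cutting off.} Let $\theta$ be smooth and increasing, with $\theta=0$ on $[0,1]$, $\theta=1$ on $[2,\infty)$, and $\theta'\leq C_p\theta^{1-p}$ for every $p\in(0,1)$. Put
$$\chi(y)=\theta\Bigl(\frac{1-|y|}\delta\Bigr)\,\theta\Bigl(\frac{|y-x|}\delta\Bigr)\,\theta\Bigl(\frac{|y-z|}\delta\Bigr),\qquad w=\chi W.$$
The chain rule and \eqref{ibp} give
\begin{equation}\label{chain}
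\mathcal L\bigl(I_0\,\E[e^{-\hA(w)}]\bigr)=I_0\,\E\Bigl[e^{-\hA(w)}\Bigl(c_0-\hA(c_1)+\frac12\iint c_2\,d\hA\,d\hA\Bigr)\Bigr],
\end{equation}
where
\begin{gather*}
c_0=I_0^{-1}\mathcal LI_0,\qquad c_1=I_0^{-1}(\mathcal L+L)(I_0w)-c_0w,\\
c_2(y,y')=2b^{-2}\,\partial_zw(y)\,\partial_zw(y')+\gamma^2K(y,y')\,w(y)w(y').
\end{gather*}
With $W$ in place of $w$, Lemma \ref{algebra} for $n=0,1,2$ says in turn that $c_0$, $c_1$ and $c_2$ vanish. So the only terms left in \eqref{chain} are those in which a derivative falls on $\chi$.

Near $\partial\D$ such a term is $W(v\partial+\tv\db)\chi$. There $\chi$ is radial, and $\bar yv+y\tv=O(1-|y|)$ by \eqref{differences}. Near $x$, the derivatives in $x$ and $y$ combine to
$$W\bigl[(v(y)-v(x))\,\partial_y+(\tv(y)-\tv(x))\,\db_y\bigr]\chi.$$
In both regions $|c_1|\leq C\chi^{1-p}W$. Near $z$, we have $|c_1|\leq C|y-z|^{-2}W$. Every term of $c_2$ contains a factor $W\partial_z\chi$, which is supported in $|y-z|\leq2\delta$ and is at most $C|y-z|^{-1}\chi^{1/2}W$. The other factor is of the same form, or is $\chi\,\partial_zW=O(|y-z|^{-1}\chi W)$.

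Let $Y_\delta$ be the integral of $W\,d\hA$ over the $2\delta$-neighbourhood of $\{x\}\cup\partial\D$, and let
$$N_\delta=\int_{|y-z|<2\delta}|y-z|^{-2}\,W\,d\hA.$$
Fix a small $\delta_0$ and let $\delta<\delta_0$. We apply H\"older's inequality and absorb powers of $\hA(w)$ into $e^{-\hA(w)}$. This bounds the random variable in \eqref{chain} by
$$C\bigl(Y_\delta^p+N_\delta+N_\delta^{1/2}(1+N_{\delta_0}^{1/2})\bigr).$$
By Lemma A, $\E[Y_\delta^p]\to0$ for a suitable $p$. Since $W\leq C|y-z|^{\gamma^2/2}$ near $z$, we have $\E[N_\delta]=O(\delta^{\gamma^2/2})$. Thus \eqref{chain} tends to $0$ uniformly as $\delta\to0$. Finally, $I_0\E[e^{-\hA(w)}]$ and its derivative $D_{f_z}$ converge boundedly to their values without cutoff.
\end{proof}

\begin{proof}[Proof of Proposition \ref{twopoint}]
Let $P$ be either of the two expectations on the right of \eqref{factor}. If $f$ is real and harmonic with $|f|\leq1$, then $1\pm f\geq0$. By monotonicity, $D_{1+f}\log P$ and $D_{1-f}\log P$ have the same sign, so that
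$$|D_f\log P|\leq|\partial_M\log P|.$$
Now $\log P$ is monotone in $M$, and bounded for $M\geq0$ locally uniformly in $(z,x)$. Hence
$$\int_n^{n+1}|D_{f_z}F_M|\,dM\to0\qquad\text{as }n\to\infty,$$
pointwise and locally boundedly. Integrating Lemma \ref{defect} over $M\in[n,n+1]$, we find that $F=\lim F_M$ satisfies $(L_0+L_1)F=0$.

By Lemma \ref{limits}, $F$ is a constant multiple of
$$(1-|z|^2)^{-2\Delta_{-b}}\,(1-|x|^2)^{-2\Delta_\alpha}\,\Phi(\eta),\qquad\text{where }-2\Delta_{-b}=1+\tfrac32b^2.$$
Using $\eta$ as one of the local coordinates, we may restrict the equation to $x=0$. There $\eta=|z|^2$, $\partial_x\eta=-\bar z(1-\eta)$, and $\tv(0)=\db\tv(0)=0$. For $g(\eta)=(1-\eta)^{1+3b^2/2}\,\Phi(\eta)$ the equation becomes, after multiplication by $z^2$,
$$\frac{\eta^2}{b^2}\,g''+\frac{\eta(2\eta-1)}{1-\eta}\,g'+\Bigl(\Delta_\alpha+\Delta_{-b}\,\frac{\eta(2-\eta)}{(1-\eta)^2}\Bigr)g=0.$$
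In particular $g$ is smooth on $(0,1)$.

It follows that $\eta^{-b\alpha/2}\Phi$ solves a hypergeometric equation. Its exponents are $0$ and $b(Q-\alpha)$ at $\eta=0$, they are $0$ and $-1-2b^2$ at $\eta=1$, and they are $b\alpha$ and $1+b^2$ at infinity. The solutions that are bounded near $\eta=1$ are the multiples of ${}_2F_1(b\alpha,1+b^2;2+2b^2;1-\eta)$. By Lemma \ref{limits}(b), $\Phi(\eta)\to1$ as $\eta\to1$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
We proved convergence and invariance after the proof of Proposition \ref{compact}, and domination is Lemma \ref{max}. In view of Lemma \ref{limits}(a), it remains to identify $U$.

Write $q=Q-\alpha>0$. Let $\eta\to0$ in Proposition \ref{twopoint}. Lemma \ref{limits}(c) and Gauss's formula for ${}_2F_1$ at $1$ give
$$\frac{U(\alpha-b)}{U(\alpha)}=U(-b)\,\frac{\Gamma(2+2b^2)}{\Gamma(1+b^2)}\cdot\frac{\Gamma(bq)}{\Gamma(1+b^2+bq)}.$$
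The function
$$U_0(\alpha)=\frac1{\Gamma(1+bq)\,\Gamma(q/b)}\qquad\text{satisfies}\qquad\frac{U_0(\alpha-b)}{U_0(\alpha)}=b^2\,\frac{\Gamma(bq)}{\Gamma(1+b^2+bq)}.$$
Therefore $\log U=\log U_0+c\alpha+\omega(\alpha)$, with a constant $c$ and a function $\omega$ of period $b$. Now $\log U$ is concave, and $(\log U_0)''\to0$ as $\alpha\to-\infty$. Translating by multiples of $b$ towards $-\infty$, we conclude that $\omega$ is concave. Being periodic, it is constant. As $U(0)=1$, we have
$$U(\alpha)=e^{c\alpha}\,U_0(\alpha)/U_0(0).$$

To find $c$, let $M\to\infty$ in \eqref{motion}. The mean of $\P^+$ has Laplacian $4Q/(1-|z|^2)^2$, so $U(\gamma)=2Q/(\pi\gamma\mu)=Q/(\pi b\mu)$. On the other hand,
$$\frac{U_0(\gamma)}{U_0(0)}=\frac{\Gamma(2+b^2)\,\Gamma(1+b^{-2})}{\Gamma(2-b^2)\,\Gamma(b^{-2}-1)}=\frac Qb\,\frac{\Gamma(b^2)}{\Gamma(1-b^2)}.$$
Hence $e^{-c\gamma}=\pi\mu\,\Gamma(b^2)/\Gamma(1-b^2)$, which is \eqref{ZZ}.
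\end{proof}

\section{Applications}

\subsection{The type of a Liouville surface}

We need one more known result.

\begin{thmB}[\cite{BSS}]
A Gaussian free field is almost surely equal to a fixed measurable function of its area measure, and this function is local.
\end{thmB}

By absolute continuity, the same function recovers every Liouville field from its area measure.

\begin{proof}[Proof of Corollary \ref{cortype}]
The disc carries $\P^+$. A Liouville field on the sphere would restrict to one on the plane, so suppose that $\phi$ is a Liouville field on $\C$. By Lemma \ref{max} and \eqref{GB}, for every $r>1$,
$$\E[A_\phi(\D)]\leq\frac{2Q}{\pi\gamma\mu}\int_\D\frac{r^2\,d^2z}{(r^2-|z|^2)^2}.$$
The right side tends to $0$ as $r\to\infty$. This is impossible, since $A_\phi(\D)>0$ almost surely.

Now let $\phi$ be an invariant Liouville field on $\D$ whose mean exists. By Lemma \ref{max}, it can be coupled with a sample $\phi^+$ of $\P^+$ so that $A_\phi\leq A_{\phi^+}$. By Lemma \ref{meanarea}, the two measures have the same mean, so they are equal almost surely. Theorem B gives $\phi=\phi^+$.
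\end{proof}

\subsection{Distributional limits of closed surfaces}\label{S:limits}

Let $X$ be a closed hyperbolic surface of genus $g$, and let $h$ be the free field on $X$ with average zero. In the coordinate of a covering map $\D\to X$, set
$$\phi=h+c+Q\log\frac2{1-|z|^2},$$
where $(h,c)$ has law proportional to
$$\exp\bigl(Q(2g-2)c-\mu A_\phi(X)\bigr)\,dc\,\P(dh).$$
This is the field of Guillarmou, Rhodes and Vargas \cite{GRV}, who show that the measure is finite. The factor $e^{Q(2g-2)c}$ is exactly what turns the Dirichlet energy of $h+c$ into that of $\phi$ in each chart. So $\phi$ is a Liouville field in the sense of Definition \ref{def}.

Integrating over $c$ shows that $A(X)$ has the Gamma distribution with shape $Q(2g-2)/\gamma$ and rate $\mu$. The hyperbolic area of $X$ is $2\pi(2g-2)$, so
\begin{equation}\label{total}
\E[A(X)]=\frac Q{2\pi\gamma\mu}\,\mathrm{area}(X).
\end{equation}
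The hyperbolic area element of $\D$ is $4\,d^2z/(1-|z|^2)^2$. Thus the constant in \eqref{total} is the same as the one in \eqref{GB}.

\begin{proof}[Proof of Corollary \ref{corlimit}]
By tightness, we may condition on the systole of $X_n$ being at least some $\delta>0$. This does not affect the other hypotheses. Let $A_n$ be the lifted measure, and let $A^+$ and $A_r^+$ be the area measures of $\P^+$ and $\P^+_r$. Fix $s<r<1$. Since the root is uniform, Fubini's theorem, \eqref{total} and \eqref{GB} give
\begin{equation}\label{equal}
\E[A_n(B_s)]=\E[A^+(B_s)].
\end{equation}

Let $E_n$ be the event that the covering map is injective on $B_r$. By assumption, $\P(E_n)\to1$. Cover $B_s$ by finitely many discs of hyperbolic radius $\delta/8$. The covering map is injective on their doubles, so Lemma \ref{max} gives $\E[A_n(B_s)\mid X_n,o_n]\leq C(\delta,s)$. Together with \eqref{equal}, this shows that
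$$\E[A_n(B_s);E_n]\to\E[A^+(B_s)].$$

On $E_n$, Lemma \ref{max} provides a coupling with $A_n\leq A_r^+$ on $B_r$, in which $A_r^+$ is independent of $(X_n,o_n)$. The total variation norm of the difference on $B_s$ therefore satisfies
$$\limsup_{n\to\infty}\E\bigl[\,|A^+_r-A_n|(B_s);E_n\bigr]\leq\E[A_r^+(B_s)]-\E[A^+(B_s)].$$
As $r\to1$, the right side tends to $0$ by \eqref{GB}, and $A^+_r$, being a dilate of $A^+$, converges to $A^+$ in law. Since $s<1$ was arbitrary, $A_n$ converges in law to $A^+$.
\end{proof}

\end{document}
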